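\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Kh}{\widehat{K}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}
\newcommand{\ph}{\hat{p}}
\newcommand{\res}{\operatorname{res}}
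\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Universality of the Askey scheme for bispectral orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider orthogonal polynomials which are eigenfunctions of an operator acting on the variable $x$. We assume only that, at infinitely many points, the operator involves a bounded number of values of a polynomial and its derivatives, taken at arbitrary places. We prove that if there are infinitely many distinct eigenvalues, then the polynomials come from the Askey-Wilson polynomials, or from one of their limiting cases, by a polynomial change of variable and finitely many Christoffel and Geronimus transformations. In the new variable, the operator is a matrix of differential operators or of difference operators on a lattice of the Askey scheme, with one exception. The exception is built on the Chebyshev weight and admits incommensurable steps. For distinct eigenvalues we describe it completely.
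\end{abstract}

\maketitle

\section{Introduction}\label{se1}

The three-term recurrence relation makes orthogonal polynomials eigenfunctions of a difference operator acting on the degree. In the terminology of Duistermaat and Gr\"unbaum \cite{DG}, they are bispectral if they also satisfy an equation
\begin{equation}\label{1.1}
Bp_n(x)=\la_np_n(x),\qquad n=0,1,2,\dots,
\end{equation}
where $B$ acts on $x$ and does not depend on $n$. Bochner \cite{Bo} settled the case of second-order differential operators, and Krall \cite{Kr} asked for all solutions of higher order. Many were obtained by Darboux transformations of the Laguerre and Jacobi polynomials \cite{GHH,GY}, and Castillo and Shapiro \cite{CS} have recently completed the classification for differential operators. Darboux transformations of the discrete classical families \cite{DI} and of the Askey-Wilson polynomials \cite{HI} lead to difference and $q$-difference equations of higher order. Iliev \cite{I} gave a uniform construction at the top of the $q$-Askey scheme, designed to contain all examples known at the time.

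In each of these works the type of the operator is prescribed. This leaves open whether the Askey scheme is the source of all bispectral orthogonal polynomials, or only of those that can be found with its own operators. For three-term equations the answer is known. Leonard \cite{Le} in the finite case, and Vinet and Zhedanov \cite{VZ1} in the infinite case, showed that such an equation on an unknown grid forces both the grid and the polynomials to be of Askey-Wilson type. As far as we know, there is no comparable result for longer equations. Other types of operators do occur. The Bannai-Ito polynomials require reflections \cite{TVZ}, and the sieved Jacobi polynomials require a dihedral group. The second example led Vinet and Zhedanov to ask for the most general operators of Dunkl type with orthogonal eigenpolynomials \cite[Section 9]{VZ2}.

In this paper we prescribe neither the type nor the order of $B$. We ask only that, for infinitely many $x$, equation \eqref{1.1} can be written as
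\begin{equation}\label{1.2}
\sum_{j=1}^{\ell}a_j(x)\,p_n^{(m_j(x))}(y_j(x))=\la_np_n(x),\qquad 0\le m_j(x)<\ell,
\end{equation}
with arbitrary complex numbers $a_j(x)$ and $y_j(x)$. This includes all the operators above, their mixtures, and difference operators on arbitrary infinite grids. We show that every solution with infinitely many eigenvalues is a rational modification of a polynomial pull-back of a family in the Askey scheme. We also determine the possible points $y_j(x)$, and this part holds for structure relations as well as for eigenvalue equations. We do not list the rational modifications which occur on each individual lattice. For differential operators, that finer question is answered in \cite{CS}.

Section~\ref{se2} fixes the notation, and Section~\ref{se3} states the results. In Section~\ref{se4} we attach to the operator a vertex-transitive graph of algebraic functions. Orthogonality forces this graph to have polynomial growth, and a theorem of Trofimov then produces the lattice. In Section~\ref{se5} we derive a Pearson equation, and in Section~\ref{se6} we use the eigenvalue equation to make it classical. Section~\ref{se7} treats the exceptional family.

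\section{Notations}\label{se2}

For a linear functional $u$ on $\C[x]$ and an operator $T$ we write $uT=u\circ T$. Polynomials are identified with multiplication operators, so $(uf)(g)=u(fg)$. We call $u$ \emph{torsion} if $uf=0$ for some polynomial $f\ne0$, and the least degree of such an $f$ is the \emph{length} of $u$. Torsion functionals are the finite combinations of values and derivatives at points. The Stieltjes series
\[
S_u(x)=\sum_{n\ge0}u(x^n)x^{-n-1}
\]
satisfies $S_{uf}\equiv fS_u$ modulo $\C[x]$, and it is rational if and only if $u$ is torsion.

Two non-torsion functionals are \emph{equivalent}, $u\sim u'$, if $uf=u'f'$ for some nonzero polynomials $f,f'$. This means that they are related by finitely many Christoffel and Geronimus transformations, or that $S_u=rS_{u'}+s$ with $r\neq0$ and $s$ rational; see \cite{Zh}.

Throughout, $u$ is quasi-definite, with monic orthogonal polynomials $p_n$ and $u(p_n^2)\ne0$. In particular, $u$ is not torsion. An operator $M$ on $\C[x]$ is \emph{banded} if, for some $d$ and all $n$, the polynomial $Mp_n$ is a combination of the $p_m$ with $|m-n|\le d$. It then has a banded adjoint $M^*$ for the form $u(fg)$. We say that $M$ has \emph{finite order} if the functionals $f\mapsto(Mf)(\xi)$ have bounded length for infinitely many $\xi\in\C$. For the operator defined by \eqref{1.1}, this is the condition \eqref{1.2}.

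A \emph{lattice} is one of the following five objects. Here $q\in\C^*$ is not a root of unity and $\theta$ is the half-step.
\[
\begin{array}{lll}
\text{(D)}&\text{differential operators in }t,&\\
\text{(L)}&t(z)=z,&\theta z=z+1/2,\\
\text{(Q)}&t(z)=z^2,&\theta z=z+1/2,\\
\text{(qL)}&t(z)=z,&\theta z=q^{1/2}z,\\
\text{(AW)}&t(z)=z+1/z,\qquad&\theta z=q^{1/2}z.
\end{array}
\]
For the last four, $\cD_k$ denotes the space of operators from $\C(t)$ to itself of the form
\[
f\mapsto\sum_{j=-k,-k+2,\dots,k}a_j(z)f(t(\theta^jz)),\qquad a_j\in\C(z).
\]
For (D), it is the space of differential operators of order at most $k$ with rational coefficients. The elements of the ring $\cD=\bigcup_k\cD_{2k}$ are the \emph{operators on the lattice}. With $y_\pm=t(\theta^{\pm1}z)$ we put
\[
Df=\frac{f(y_+)-f(y_-)}{y_+-y_-},\qquad Af=\frac{f(y_+)+f(y_-)}2.
\]
For (D) we put $y_\pm=t$, $D=d/dt$ and $A=1$.

A quasi-definite functional on $\C[t]$ is \emph{classical} if its orthogonal polynomials are eigenfunctions of a nonzero operator $\phi D^2+\psi AD$ with $\deg\phi\le2$ and $\deg\psi\le1$. These are the polynomials of the Askey scheme: the Askey-Wilson polynomials and their limiting cases, with complex parameters \cite{Bo,GH,KLS,VZ1}. The Chebyshev functional, with $S_v(t)=(t^2-4)^{-1/2}$, is classical.

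A \emph{multi-step operator} is an operator from $\C(t)$ to itself, where $t=z+1/z$, given by a finite sum
\[
f\mapsto\sum_{\ga\in\C^*}\sum_{i\ge0}a_{\ga,i}(z)\,f^{(i)}\Big(\ga z+\frac1{\ga z}\Big),\qquad a_{\ga,i}\in\C(z).
\]
Finally, if $t=\pi(x)$ is a polynomial of degree $N\geq1$, then $\C[x]=\bigoplus_{j<N}x^j\C[t]$. A functional $u$ on $\C[x]$ therefore has $N$ \emph{components} $u_j=ux^j|_{\C[t]}$, and an operator on $\C[x]$ is an $N\times N$ matrix of operators on $\C[t]$, its \emph{entries}.

\section{Statement of the main results}\label{se3}

\begin{Theorem}\label{th3.1}
Suppose that $Bp_n=\la_np_n$ for all $n$, where $B$ has finite order and $\la_n$ takes infinitely many values. Then there exist a nonconstant polynomial $\pi$, a classical functional $v$, and rational functions $r\ne0$ and $s$ such that
\begin{equation}\label{3.1}
S_u(x)=r(x)\,S_v(\pi(x))+s(x).
\end{equation}
They can be chosen so that, in the variable $t=\pi(x)$, one of the following holds.
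\begin{itemize}
\item[(i)] The entries of $B$ are operators on the lattice of $v$.
\item[(ii)] The entries of $B$ are multi-step operators, and $v$ is the Chebyshev functional.
\end{itemize}
\end{Theorem}

The hypothesis on $\la_n$ is needed, since the orthogonal polynomials of any even functional are eigenfunctions of $f(x)\mapsto f(-x)$. The description of the operator, however, does not depend on an eigenvalue equation.

\begin{Theorem}\label{th3.2}
Let $M$ be a banded operator of finite order. There is a nonconstant polynomial $t=\pi(x)$ such that either all entries of $M$ are operators on one lattice, or they are multi-step operators and $S_u=r\sqrt{\pi^2-4}+s$ with $r,s$ rational.
\end{Theorem}

For distinct eigenvalues, the second case of Theorem~\ref{th3.1} has an exact description.

\begin{Theorem}\label{th3.3}
If the $\la_n$ are pairwise distinct and Theorem~\ref{th3.1}(ii) holds, then for some rational function $r$ we have
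\begin{equation}\label{3.2}
S_u(x)\equiv r(x)\sqrt{\pi(x)^2-4}\pmod{\C[x]}.
\end{equation}
Conversely, let $\pi$ be any nonconstant polynomial and $r$ any rational function such that the functional defined by \eqref{3.2} is quasi-definite. Then its orthogonal polynomials are eigenfunctions of an operator of finite order with pairwise distinct eigenvalues.
\end{Theorem}

In particular, every quasi-definite polynomial multiple of the Chebyshev weight is bispectral. Example~\ref{ex7.1} shows that this gives families which no single lattice can produce.

\section{The lattice}\label{se4}

In this section and the next, $M$ is a banded operator of finite order.

\subsection{Auxiliary facts}

Put $K=\C(x)$. We embed its algebraic closure $\Kb$ in the field of Puiseux series at infinity, which defines $\deg$ on $\Kb$. A linear map $T:\C[x]\to K$ is the same as a $K$-linear form on $K[y]$, namely $y^n\mapsto T(x^n)$. For $0\ne P\in K[y]$, let $\cE(P)$ be the space of maps whose form vanishes on the ideal $(P)$. We say that $P$ \emph{annihilates} these maps. This is a version of the ad-condition of \cite{DG}.

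Over $\Kb$, the space $\cE(P)$ has the basis $f\mapsto f^{(i)}(y)$, where $y$ is a root of $P$ of multiplicity greater than $i$. Hence $T\in\cE(P)$ has a unique representation
\begin{equation}\label{4.1}
Tf=\sum_{y,i}a_{y,i}f^{(i)}(y),\qquad a_{y,i}\in\Kb.
\end{equation}
The elements $y$ which occur are the \emph{branches} of $T$. If none of them is constant, then \eqref{4.1} extends $T$ to an operator on $K$. We denote by $P_T$ the annihilating polynomial of least degree, normalized to be primitive in $\C[x][y]$.

\begin{Lemma}\label{le4.1}
The operators $M$ and $M^*$ have annihilating polynomials, and $P_{M^*}(x,y)$ is proportional to $P_M(y,x)$. If $\ell$ is the total degree of $P_M$, then $P_M$ contains both $x^\ell$ and $y^\ell$.
\end{Lemma}

\begin{proof}
If $f\mapsto(Mf)(\xi)$ has length at most $m$, then the infinite Hankel matrix $(M(x^{i+j}))$ has rank at most $m$ at $x=\xi$. Its minors of size $m+1$ are thus polynomials with infinitely many zeros, and they vanish. A linear relation between the first $m+1$ columns gives an annihilating polynomial. Taking adjoints in $\sum P_{ij}x^iMx^j=0$, we see that $P_{M^*}(x,y)$ and $P_M(y,x)$ divide each other.

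Let $\ell=\deg_yP_M$, let $y_0$ be a root, and put $h=P_M/(y-y_0)$. The linear form of $M$ sends $hy^n$ to $cy_0^n$, where $c\ne0$ by minimality. So $y_0^n$ is a combination of $Mx^n,\dots,Mx^{n+\ell-1}$ with coefficients independent of $n$. These are polynomials of degree at most $n+\mathrm{const}$. Therefore $y_0$ is integral over $\C[x]$ and $\deg y_0\le1$. It follows that $P_M$ has total degree $\ell$ and contains $y^\ell$. The same argument for $M^*$ gives $x^\ell$.
\end{proof}

Let $P$ be the least common multiple of $y-x$, $P_M$ and $P_{M^*}$. It is symmetric up to sign. Each of its roots has the form $y=\mu x+o(x)$ with $\mu\ne0$, and we call $\mu$ the \emph{multiplier}. Put
\[
\cM=\cE(P)=K+KMK+KM^*K,\qquad \cR=\bigcup_m\cM^m,
\]
where $\cM^m$ is the span of the products of $m$ elements of $\cM$. Let $W$ be the $\C$-span of $x^j$, $Mx^j$ and $M^*x^j$ for $0\le j\le\deg P$. Then $\cM=KW$. Since $\cM$ is a $K$-bimodule, $\cM^m=KW^m$.

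Join $y,y'\in\Kb\setminus\C$ by an edge if $P(y,y')=0$, and let $\cS$ be the connected component of $x$. This is a form of the generic graph of a correspondence \cite{Kri}. The group $\operatorname{Aut}(\Kb/\C)$ acts transitively on $\Kb\setminus\C$ and preserves the edges. Hence
\[
\widetilde G=\{g\in\operatorname{Aut}(\Kb/\C):gx\in\cS\}
\]
is a group which acts transitively on the locally finite graph $\cS$. By Lemma~\ref{le4.1}, all vertices of $\cS$ have degree one at infinity, and each is integral over the ring generated by any other.

\begin{Lemma}\label{le4.2}
The branches of the operators in $\cM^m$ are exactly the vertices at distance at most $m$ from $x$. The ring $\cR$ consists of all operators \eqref{4.1} on $K$ with branches in $\cS$, where $i$ is arbitrary if $P$ has a multiple root, and $i=0$ otherwise.
\end{Lemma}

\begin{proof}
The space $\cM^m$ is finite-dimensional over $K$ and stable under right multiplication by $x$. It is therefore the annihilator of an ideal of $K[y]$, so $\cM^m=\cE(P_m)$ for some $P_m$.

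Write $\partial=d/dx$. For $g\in\widetilde G$ we have $f^{(i)}(gx)=g(\partial^if)$. Thus $\Kb\cM^{m+1}$ is spanned by the maps $g\partial^iT$, where $T\in\cM^m$ and $gx$ is a root of $P$ of multiplicity greater than $i$. Their branches have the form $gy'$ with $y'$ a root of $P_m$, and all of these occur already for $i=0$. The first claim follows by induction.

If $P$ has simple roots, no derivatives arise. If $gx$ is a multiple root, then $g^{-1}x$ is also a root, and $\Kb\cM^2$ contains $g^{-1}g\partial=\partial$. So $\partial\in\cM^2$, and all derivatives occur.
\end{proof}

\subsection{Polynomial growth}

Let $\nu(m)$ be the number of distinct products of $m$ multipliers of roots of $P$. It grows at most polynomially.

\begin{Lemma}\label{le4.3}
We have $\dim_K\cM^m=O(m\,\nu(2m))$.
\end{Lemma}

\begin{proof}
Let $d$ bound the bandwidth of the elements of $W$. For $T\in W$, put $f=x^n$ in \eqref{4.1}, write $y=\mu x(1+\eta)$ with $\deg\eta<0$, and expand by the binomial theorem. For all $n\ge0$ this gives
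\begin{equation}\label{4.2}
Tx^n=\sum_{i\ge0}c_i(n)x^{n+d-i},\qquad c_i(n)=\sum_\mu c_{i,\mu}(n)\mu^n.
\end{equation}
Here $c_{i,\mu}$ is a polynomial of degree at most $C(i+1)$, with $C$ independent of $T$ and $i$, and $c_i(n)=0$ when $n+d-i<0$.

Composing these formulas, we find that for $T\in W^m$ the coefficient of $x^{n+md-i}$ in $Tx^n$ is an exponential polynomial in $n$. Its exponents are products of $m$ multipliers, and its polynomial degree is at most $C(i+m)$. If these coefficients vanish for all $i\le2md$, then $\deg Tp_n<n-md$ for every $n$. As $T$ has bandwidth at most $md$, this forces $T=0$. Hence $\dim_\C W^m=O(m^2\nu(m))$.

Now choose a $K$-basis of $\cM^m$ in $W^m$. Multiplying it on the left by $1,x,\dots,x^m$ gives $\C$-independent elements of $W^{2m}$. So $(m+1)\dim_K\cM^m\le\dim_\C W^{2m}$.
\end{proof}

By Lemmas \ref{le4.2} and \ref{le4.3}, the balls in $\cS$ grow polynomially. We can therefore use the following extension of Gromov's theorem.

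\begin{Theorem}[Trofimov \cite{Tr}]\label{th4.4}
Let $X$ be a connected, locally finite, vertex-transitive graph of polynomial growth. Its vertices have an $\operatorname{Aut}(X)$-invariant partition into finite blocks such that the group induced on the set of blocks is finitely generated, is virtually nilpotent, and has finite point stabilizers.
\end{Theorem}

\subsection{Construction of the lattice}

\begin{Proposition}\label{pr4.5}
There is a nonconstant polynomial $t=\pi(x)$ such that $\cS=\{y:\pi(y)\in\cT\}$, where one of the following holds.
\begin{itemize}
\item[(a)] $\cT=\{t\}$.
\item[(b)] $t=z$ or $t=z^2$, $\cT=\{t(z+j):j\in\Z\}$, and $\cR$ contains no derivatives.
\item[(c)] $t=z$ or $t=z+1/z$, and $\cT=\{t(\ga z):\ga\in\Gamma\}$, where $\Gamma\subset\C^*$ is a nontrivial, finitely generated, torsion-free group.
\end{itemize}
\end{Proposition}

\begin{proof}
Apply Theorem~\ref{th4.4}, taking a single block if $\cS$ is finite. Let $t$ be the product of the $N$ vertices in the block of $x$. It is fixed by $\operatorname{Gal}(\Kb/K)$, integral over $\C[x]$, and of degree $N$ at infinity. Hence $t=\pi(x)$ is a polynomial of degree $N$.

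The stabilizer of the block in $\widetilde G$ fixes $t$ and is transitive on the block. So the block is the set of all $N$ roots of $\pi(y)=t$, and its stabilizer is $\operatorname{Gal}(\Kb/\C(t))$. The blocks are thus the fibers of $\pi$ over $\cT=\widetilde Gt$. If $\cS$ is finite, we obtain (a).

Suppose that $\cS$ is infinite. The image $G$ of $\widetilde G$ in the permutations of $\cT$ is infinite, finitely generated and virtually nilpotent, and the stabilizer $H$ of $t$ is finite. Therefore $L=\C(\cT)$ is a finite Galois extension of $\C(t)$ with group $H$. The integral closure of $\C[t]$ in $L$ is $G$-stable. It is the coordinate ring of a smooth affine curve $Z$, on which $G$ acts faithfully, and $\C[Z]^H=\C[t]$. A smooth affine curve with infinitely many automorphisms is $\C$ or $\C^*$.

We may replace $H$ by a larger finite subgroup $H'\subset G$, and $t$ by a generator of $\C[Z]^{H'}$. The new $t$ is a polynomial in the old one, and $\cS$ is still the full preimage of $Gt$.

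\emph{Case 1: $Z=\C^*$.} The group $H$ is transitive on the poles $0,\infty$ of $t$. After rescaling $z$, it contains $z\mapsto1/z$. Then $G$ is generated by this involution and a finitely generated group of dilations. Let $k$ be the order of the torsion subgroup of the dilations. Taking $z^k+z^{-k}$ for $t$, and renaming $z^k$ as $z$, we obtain (c).

\emph{Case 2: $Z=\C$, and $G$ contains no nontrivial translation.} Then $G$ is abelian and has a fixed point, which we take to be $0$. With $k$ as above, we take $z^k$ for both $t$ and $z$, and again obtain (c).

\emph{Case 3: $Z=\C$, and the translations in $G$ form a group $\Lambda\ne0$.} The iterated commutators of $z\mapsto\alpha^kz+\beta$ with a translation by $h$ are translations by $\pm(\alpha^k-1)^jh$. Since $G$ is virtually nilpotent, the linear parts of its elements are roots of unity. So $\Lambda$ has finite index and is finitely generated.

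For $y\in\cS$ we have $\pi(y)=t(\alpha z+\beta)$, where $\alpha$ is a root of unity and $t(z)$ is a polynomial. Hence all multipliers are roots of unity, $\nu$ is bounded, and $\dim_K\cM^m=O(m)$. Two independent translations would give at least $cm^2$ vertices in the ball of radius $m$, for some $c>0$. If $\cR$ contained derivatives, then $\cM^{3m}$ would contain $\cM^m\partial^i$ for $i\le m$ and would have dimension at least $m^2$. Both are impossible. So we may assume that $\Lambda=\Z$, and then the linear parts are $\pm1$. Taking $H'$ to be trivial or generated by a reflection, normalized to $z\mapsto-z$, we obtain (b).
\end{proof}

\section{The Pearson equation}\label{se5}

\subsection{Passing to the variable $t$}

Let $\cE$ be the ring of operators \eqref{4.1} on $K$ whose branches are nonconstant and integral over $\C[x]$. Each $T\in\cE$ has a monic annihilating polynomial, so $gT$ preserves $\C[x]$ for some polynomial $g\ne0$. The resultant in $x$ of $P_T(x,y)$ and $g(x)$ is a nonzero polynomial $g'(y)$ in the ideal which they generate. So $Tg'$ also preserves $\C[x]$.

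Thus $\cE$ is the right ring of fractions, with denominators in $\C[x]$, of its subring preserving $\C[x]$. Since every functional is divisible by every nonzero polynomial, the space
\[
\cV=\C[x]^*/\{\text{torsion functionals}\}
\]
is a right $\cE$-module. We write $[u]$ for the class of $u$, and we use the same notation in the variable $t$.

The right $K$-space $\sum_jx^jMK$ is finite-dimensional by Lemma~\ref{le4.1}. Left multiplication by a nonzero polynomial is injective on it, hence bijective, so this space is $KMK$. Since $ux^jM=uf$ with $f=M^*(x^j)$, and similarly for $M^*$, we conclude that
\begin{equation}\label{5.1}
[u]K\ \text{ is stable under }\ \cR.
\end{equation}

Let $\cR_0$ be the ring of operators on $\C(t)$ with branches in $\cT$, where derivatives are allowed exactly when $\cR$ contains them. Define a $\C[t]$-linear map $E:\C[x]\to\C[t]$ by
\[
Ef=\sum_{\pi(y)=t}\frac{f(y)}{\pi'(y)}.
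\]
This is the coefficient of $x^{-1}$ in $f(x)/(\pi(x)-t)$. Hence $E(x^j)=0$ for $j<N-1$, the value $E(x^{N-1})$ is a nonzero constant, and
\begin{equation}\label{5.2}
S_{vE}(x)=S_v(\pi(x))\qquad\text{for }v\in\C[t]^*.
\end{equation}
By Lemma~\ref{le4.2} and Proposition~\ref{pr4.5}, we have $TE\in\cR$ for $T\in\cR_0$, and $ET|_{\C(t)}\in\cR_0$ for $T\in\cR$. In particular, the entries of $M$ lie in $\cR_0$.

\begin{Lemma}\label{le5.1}
\textup{(a)} If $[u']\in[vE]K$, then $[u'_j]\in[v]\C(t)$ for all $j$. In particular, $[v'E]\in[vE]K$ implies $[v']\in[v]\C(t)$.

\textup{(b)} There is a non-torsion functional $v_0$ on $\C[t]$ such that $u\sim v_0E$ and $[v_0]\C(t)$ is stable under $\cR_0$.
\end{Lemma}

\begin{proof}
(a) We have $u'g=vEg'$ for some polynomials $g\ne0$ and $g'$. Every polynomial in $x$ divides a nonzero polynomial in $t$, so we may take $g\in\C[t]$. Evaluation on $x^j\C[t]$ gives $u'_jg=vf$ with $f=E(g'x^j)$. For the second claim, the last component of $v'E$ is a nonzero multiple of $v'$.

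(b) Some component $v_0=u_j$ is not torsion. If $T\in\cR_0$ preserves $\C[t]$, then $v_0TE=u\,x^jTE$, whose class lies in $[u]K$ by \eqref{5.1}. For $T=1$ this gives $u\sim v_0E$. By (a), it then gives $[v_0T]\in[v_0]\C(t)$. Every element of $\cR_0$ is such a $T$ divided on the right by a polynomial.
\end{proof}

\subsection{First-order operators}

Fix a lattice. Following Magnus \cite{Ma}, we describe it by the conic $F(t,y)=(y-y_+)(y-y_-)$. In all five cases $F$ is a symmetric polynomial with quadratic part $(y-\theta t)(y-\theta^{-1}t)$. In such formulas $\theta$ stands for $q^{1/2}$ in the cases (qL) and (AW), and for $1$ otherwise.

The elements of $\cD_1$ are the operators
\[
R_af=\sum_{y:\,F=0}\operatorname*{Res}_y\frac{a(t,y)f(y)\,dy}{F(t,y)}=\phi\,Df+\psi\,D(tf),\qquad a=\phi+\psi y\in\C(t)[y]/(F).
\]
We have $\chi R_a\chi'=R_{\chi(t)a\chi'(y)}$ for rational $\chi,\chi'$. The values of $R_a$ at $1$ and $t$ show that it preserves $\C[t]$ if and only if $\phi,\psi\in\C[t]$.

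Suppose that $R=R_a\ne0$ preserves $\C[t]$, and put $\deg R=\max(\deg\phi-1,\deg\psi)\ge-1$. We have $Dt^n=\ka_nt^{n-1}+\cdots$, where $\ka_n=(\theta^n-\theta^{-n})/(\theta-\theta^{-1})$, or $\ka_n=n$ if $\theta=1$. Hence
\begin{equation}\label{5.3}
Rt^n=d_nt^{n+\deg R}+\cdots,\qquad d_n=\phi_0\ka_n+\psi_0\ka_{n+1},\qquad(\phi_0,\psi_0)\ne(0,0).
\end{equation}
Since $\ka_n\ka_{m+1}-\ka_m\ka_{n+1}=\ka_{n-m}$, at most one $d_n$ vanishes. Consequently, the image of $R$ in $\C[t]$ has codimension at least $\deg R$. Also $\deg(\chi R\chi')=\deg R+\deg\chi+\deg\chi'$ whenever the rational multiple $\chi R\chi'$ preserves $\C[t]$.

Put $a^{\top}(t,y)=a(y,t)$. Then
\begin{equation}\label{5.4}
S_{vR_a}\equiv-R_{a^\top}S_v\pmod{\C[t]}.
\end{equation}
Indeed, $\sum_n(R_at^n)\,y^{-n-1}$ is the expansion of $a/F$ at $y=\infty$, up to a polynomial. Decompose $a/F$ into partial fractions in $t$ and apply $v$.

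\begin{Lemma}\label{le5.2}
Let $v$ be a non-torsion functional such that $[v]\C(t)$ is stable under $\cD$. There is a nonzero $R=R_a\in\cD_1$ with $[v]R=0$, unique up to a right factor in $\C(t)$. The element $a$ is invertible, and every $T\in\cD$ with $[v]T=0$ has the form $RT'$ with $T'\in\cD_{2k-1}$ for some $k$.
\end{Lemma}

\begin{proof}
The space $\cD_k$ has right dimension $k+1$ over $\C(t)$. As in Lemma~\ref{le4.2}, the products $\cD_1\cD_1$ span $\cD_2$, which contains $1$. So $\xi\cD_1\ne0$ for every nonzero $\xi\in\cV$.

Suppose that $\xi\ne0$ and $\xi R_a=0$ with $a\ne0$. If $a$ were a zero divisor, $R_a$ would be a rational multiple of a shift or of the identity, hence invertible in $\cE$. So $a$ is invertible. The extreme coefficients of $R_a$ are then nonzero. Thus $T'\mapsto R_aT'$ is injective, and $R_a\cD_{2k-1}$ contains no nonzero multiplication operator. Counting dimensions, we get
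\begin{equation}\label{5.5}
\cD_{2k}=R_a\cD_{2k-1}\oplus\C(t).
\end{equation}

It remains to find $R$. If $[v]D=0$, take $R=D$. Otherwise put $\xi=[v]D$. By stability, $\xi\cD_1=[v]\C(t)$. So a nonzero element of $\cD_1$ kills $\xi$, and \eqref{5.5} gives $\xi\cD_2=\xi\C(t)$. Therefore $[v]\cD_1\subset\xi\C(t)$ has dimension exactly one. This proves existence and uniqueness, and the last claim follows from \eqref{5.5}.
\end{proof}

\subsection{Several steps}

The next proof is a first-order case of rationality theorems of Ramis and of B\'ezivin and Boutabaa; see \cite{SS} and the references there. We include it because we make no assumption on $|\ga|$.

\begin{Proposition}\label{pr5.3}
In case \textup{(c)} of Proposition~\ref{pr4.5}, suppose that $\Gamma$ is not cyclic or that $\cR$ contains derivatives. Then $t=z+1/z$, and $v_0$ is equivalent to the Chebyshev functional.
\end{Proposition}

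\begin{proof}
Regard $S=S_{v_0}$ as an element of $\C((1/z))$. Since $S\notin\C(t)$, it is enough to show that $S\in\C(z)$. Assume the contrary. Let $\ga\in\Gamma$ act by $z\mapsto\ga z$, and put $\delta=z\,d/dz$. For $\ga\neq1$, apply Lemma~\ref{le5.2} and \eqref{5.4} to the lattice with $q=\ga$. This gives $\ga S\in\C(z)S+\C(z)$. If derivatives occur, the lattice (D) gives the same for $\delta S$. We are free to replace $S$ by $\rho S+\rho'$ with $\rho\ne0$ and $\rho'$ rational.

Suppose first that $\ga_1,\ga_2\in\Gamma$ are multiplicatively independent, and write $\ga_iS=a_iS+b_i$. Commutativity gives $a_1\cdot\ga_1a_2=a_2\cdot\ga_2a_1$. The divisors on $\C^*$ form a free module over $\Z[\ga_1^{\pm1},\ga_2^{\pm1}]$, in which $\ga_1-1$ and $\ga_2-1$ are distinct primes. Hence $\dv a_i=(\ga_i-1)\Delta$ for one divisor $\Delta$, and we may assume that $a_i=c_iz^{k_i}$. Then $\ga_1^{k_2}=\ga_2^{k_1}$, so $k_1=k_2=0$. Next, $(\ga_1-c_1)b_2=(\ga_2-c_2)b_1$. The polar parts on $\C^*$ form a free module over $\C[\ga_1^{\pm1},\ga_2^{\pm1}]$. By the same reasoning, we may assume that $b_1$ is a Laurent polynomial.

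Suppose next that $\ga_1S=a_1S+b_1$ with $\ga_1\ne1$, and $\delta S=a_2S+b_2$. Then $\delta a_1/a_1=(\ga_1-1)a_2$. Summing residues shows that $\dv a_1$ has degree zero on every $\ga_1$-orbit. So we may assume that $a_1=c_1z^k$. Now $(\ga_1-1)a_2=k$ forces $k=0$ and $a_2=c_2\in\C$. Hence $(\delta-c_2)b_1=(\ga_1-c_1)b_2$. After subtracting a rational function from $S$, we may assume that $b_2$ has only simple poles on $\C^*$. Then $b_1$ has none.

In both cases $(\ga_1-c_1)S$ is a Laurent polynomial. Since $\ga_1^n=c_1$ for at most one $n$, the series $S$ is a Laurent polynomial too. This is a contradiction.
\end{proof}

Outside the situation of Proposition~\ref{pr5.3}, either $\cR_0=\C(t)$, or $\cR_0=\cD$ for one of the five lattices. Together with Lemma~\ref{le5.1} and \eqref{5.2}, this proves Theorem~\ref{th3.2}.

\section{Reduction to the Askey scheme}\label{se6}

We now prove Theorem~\ref{th3.1}. Take $M=B=B^*$. In the situation of Proposition~\ref{pr5.3} we obtain (ii). If $\cR_0=\C(t)$, then $B$ is an $N\times N$ matrix over $\C[t]$ and has at most $N$ eigenvalues, which is excluded. So we may assume that $\cR_0=\cD$.

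A \emph{Pearson pair} $(v,R)$ consists of a functional $v\sim v_0$ and a nonzero $R\in\cD_1$ which preserves $\C[t]$ and satisfies $vR=0$. Such pairs exist by Lemma~\ref{le5.2}, after multiplying $R$ on the right by a polynomial. We fix one for which $\deg R$ is minimal, in analogy with the class of a semiclassical functional \cite{Mar}. The main step is to show that $R$ divides every relation satisfied by $v$, without denominators.

\subsection{Auxiliary facts}

An \emph{orbit} is a set $\omega=\{t(\theta^jz_0):j\text{ even}\}$. Its \emph{companion} $\omega'$ is obtained by taking $j$ odd. For (D), and for the origin in (qL), $\omega=\omega'$ is a single point, which we call \emph{fixed}. The orbits partition $\C$, and $\omega\mapsto\omega'$ is an involution. Put
\[
\Kh_\omega=\prod_{c\in\omega}\C((t-c))\ \supset\ \Ah_\omega=\prod_{c\in\omega}\C[[t-c]].
\]

If $\omega$ is not fixed, substitute $z=\theta^j(z_0+\ep)$ in the cases (L) and (Q), and $z=\theta^j(z_0e^{\ep})$ in the other two. This identifies $\Kh_\omega$ and $\Kh_{\omega'}$ with spaces of sequences $f_j\in\C((\ep))$, indexed by even and odd $j$ respectively. The sequences are arbitrary, with one exception. If $t(z)$ has degree two and its involution sends $z_0$ to $\theta^mz_0$ with $m$ even, they are subject to $f_{m-j}(-\ep)=f_j(\ep)$.

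Let $\cZ$ be the ring of constant sequences without poles. It is $\C[[\ep]]$, or $\C[[\ep^2]]$ in the exceptional case. For a fixed orbit put $\cZ=\C$. Operators in $\cD_{2k-1}$ map $\Kh_\omega$ and $\Kh_{\omega'}$ to each other and commute with $\cZ$. If $a$ is invertible, the ratio of two nonzero solutions of $R_ag=0$ in $\Kh_{\omega'}$ is invariant under $\theta^2$, or has zero derivative in case (D). It therefore lies in the fraction field of $\cZ$. Since $\cZ$ is a valuation ring, we obtain:
\begin{equation}\label{6.1}
\text{of two solutions of $R_ag=0$ in $\Kh_{\omega'}$, one is a $\cZ$-multiple of the other.}
\end{equation}

Let $R_a$ preserve $\C[t]$. Consider the rational functions $g\notin\C[t]$ with $R_ag\in\C[t]$. We call such a function \emph{primitive} if its denominator $\chi'$ is minimal among theirs with respect to divisibility. In that case
\begin{equation}\label{6.2}
\{h\in\chi'^{-1}\C[t]:R_ah\in\C[t]\}=\C g+\C[t],
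\end{equation}
because subtracting a multiple of $g$ from $h$ lowers the order of a pole.

\begin{Lemma}\label{le6.1}
If $g$ is primitive with denominator $\chi'$, there is a polynomial $\chi$ of degree $\deg\chi'-1$ such that $\chi R_a\chi'^{-1}$ preserves $\C[t]$.
\end{Lemma}

\begin{proof}
We first show that $g$ has a pole $c$ for which $a(t,c)$ and $F(t,c)$ have a common root. Suppose that $g$ has a pole of order $m$ at a fixed point $c$. The coefficient of $(t-c)^{-m-1}$ in $R_ag$ is a nonzero multiple of $a(c,c)$, so $a(c,c)=0$. Otherwise, choose an orbit containing a pole, and let $c=t(\theta^jz_0)$ be the pole with the largest index $j$. Consider
\[
(y_+-y_-)R_ag=a(t,y_+)g(y_+)-a(t,y_-)g(y_-)
\]
at $z=\theta^{j+1}z_0$. The left side and the first term on the right are regular there, while $g(y_-)$ has a pole. So $a(t,y_-)$ vanishes there, as required.

By the residue theorem, $R_a\big((t-c)^{-1}\big)\equiv-a(t,c)/F(t,c)$ modulo $\C[t]$. Its denominator $\chi_1$ therefore has degree at most one, and $R_1=\chi_1R_a(t-c)^{-1}$ preserves $\C[t]$. If $\chi_1=1$, primitivity gives $\chi'=t-c$, and we are done.

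Otherwise $\deg\chi'>1$, and we claim that $(t-c)g$ is primitive for $R_1$. Suppose that $h\notin\C[t]$ has $R_1h\in\C[t]$, and that its denominator properly divides $\chi'/(t-c)$. Then $R_a(h/(t-c))\in\chi_1^{-1}\C[t]$. So $R_a\big((h-\beta)/(t-c)\big)$ is a polynomial for a suitable constant $\beta$, contrary to the primitivity of $g$. The lemma now follows by induction on $\deg\chi'$.
\end{proof}

We return to the minimal pair $(v,R)$, with $R=R_a$.

\begin{Lemma}\label{le6.2}
\textup{(a)} No nonzero torsion functional $\tau$ satisfies $\tau R=0$. Consequently $R:\Ah_{\omega'}\to\Ah_\omega$ is surjective for every orbit.

\textup{(b)} If $g$ is primitive for $R$, then $v(Rg)\ne0$.
\end{Lemma}

\begin{proof}
(a) For such a $\tau$, the function $S_\tau$ is rational and is not a polynomial, while $R_{a^\top}S_\tau\in\C[t]$ by \eqref{5.4}. Lemma~\ref{le6.1} gives $\chi,\chi'$ with $\deg\chi'=\deg\chi+1$ such that $\chi(t)a^\top$ is divisible by $\chi'(y)$ in $\C[t,y]/(F)$. Exchanging $t$ and $y$, we see that $\chi'^{-1}R\chi$ preserves $\C[t]$. Then $(v\chi',\chi'^{-1}R\chi)$ is a Pearson pair of smaller degree, which is impossible.

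The space $\Ah_\omega$ is the full dual of the space of torsion functionals supported on $\omega$. So $R:\Ah_{\omega'}\to\Ah_\omega$ is the transpose of an injective map, and it is surjective.

(b) Suppose that $v(Rg)=0$, and put $R_1=\chi R\chi'^{-1}$ as in Lemma~\ref{le6.1}. Define a functional $v_1$ on $\chi\C[t]+R_1\C[t]$ by $v_1(\chi f+R_1h)=v(f)$. This is consistent: if $\chi f=R_1h$, then $f=R(h/\chi')$, and $v(f)=0$ by \eqref{6.2}. Any extension of $v_1$ to $\C[t]$ satisfies $v_1\chi=v$ and $v_1R_1=0$. This again contradicts minimality.
\end{proof}

\begin{Proposition}\label{pr6.3}
If $T\in\cD$ preserves $\C[t]$ and $vT=0$, then $T=RT'$, where $T'$ preserves $\C[t]$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{le5.2}, $T=RT'$ with $T'\in\cD_{2k-1}$. Let $\cU$ be the space of polar parts of the functions $T'f$, for $f\in\C[t]$. Every $g\in\cU$ satisfies $Rg\in\C[t]$ and $v(Rg)=0$. We must show that $\cU=0$.

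The polar part of $T'f$ on $\omega'$ depends only on finitely many Taylor coefficients of $f$ at points of $\omega$, and it vanishes for all but finitely many orbits. By polynomial interpolation, $\cU$ is the direct sum of the spaces $\cU_{\omega'}$ of polar parts of $T'\Ah_\omega$. Since $T'$ commutes with $\cZ$, each $\cU_{\omega'}$ is a $\cZ$-module.

Suppose that $0\ne g\in\cU_{\omega'}$. Choose a primitive $g_0$ whose denominator divides that of $g$. By Lemma~\ref{le6.2}(a), we can subtract elements of $\Ah_{\omega'}$ from $g$ and $g_0$ to obtain solutions $\hat g,\hat g_0\in\Kh_{\omega'}$ of $R\hat g=R\hat g_0=0$ with the same polar parts. Now use \eqref{6.1}. If $\hat g_0\in\cZ\hat g$, then the polar part of $g_0$ lies in $\cU$. If $\hat g\in\cZ\hat g_0$, then the denominator of $g$ divides that of $g_0$, and \eqref{6.2} gives the same conclusion. In both cases $v(Rg_0)=0$, contrary to Lemma~\ref{le6.2}(b).
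\end{proof}

\subsection{Use of the eigenvalue equation}

\begin{Proposition}\label{pr6.4}
Every functional $v'$ with $v'R=0$ is a constant multiple of $v$. Consequently $\deg R\le1$.
\end{Proposition}

\begin{proof}
By \eqref{4.2}, $\la_n$ is an exponential polynomial in $n$. Let $m$ be the order of the torsion subgroup of the group generated by its exponents. The Skolem-Mahler-Lech theorem \cite{Lech} says that the zeros of an exponential polynomial form a finite union of points and arithmetic progressions. So on each residue class modulo $m$, the sequence $\la_n$ is either constant or takes every value finitely often. Hence infinitely many $p_n$ have eigenvalues of finite multiplicity.

The span of these $p_n$ contains a nonzero multiple of any given nonzero polynomial. Since $u\sim vE$, we can choose $g\ne0$ in this span and a polynomial $g'\neq0$ such that $ug=vEg'$. Let $h$ be a polynomial whose roots are the eigenvalues which occur in $g$. Then $h(B)g=0$. As $B$ is symmetric, $ug\,h(B)=0$. So the operators
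\[
T_j=E\,g'\,h(B)\,x^j\big|_{\C[t]}\in\cD,\qquad 0\le j<N,
\]
preserve $\C[t]$ and satisfy $vT_j=0$.

By Proposition~\ref{pr6.3}, also $v'T_j=0$ for all $j$, that is, $v'Eg'h(B)=0$. Thus $v'Eg'$ vanishes on all but finitely many $p_n$, so it equals $uf$ for a polynomial $f$. Lemma~\ref{le5.1}(a) gives $[v']=[v]\rho$ with $\rho\in\C(t)$.

Now $[v]\rho R=0$, so $\rho R=R\rho'$ for some $\rho'\in\C(t)$ by Lemma~\ref{le5.2}. Since $a$ is invertible, $\rho(t)=\rho'(y)$ modulo $F$. Hence $D\rho'=0$, and $\rho=\rho'$ is constant. The functional $v'-\rho v$ is torsion and is killed by $R$, so it vanishes by Lemma~\ref{le6.2}(a). The image of $R$ therefore has codimension one, and $\deg R\le1$ by \eqref{5.3}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th3.1}]
It remains to find a classical functional equivalent to $v$. Minimality is no longer needed. Multiplying $R$ on the right by a polynomial, we may assume that $\deg R=1$.

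We first arrange that $d_n\ne0$ for all $n\ge0$ in \eqref{5.3}. Suppose that $d_k=0$ for some $k\geq0$. Since $\ka_{k+1}-\theta^{\pm1}\ka_k=\theta^{\mp k}\ne0$, we have $\phi_0+\psi_0\theta^{\pm1}\ne0$. So the conics $a=0$ and $F=0$ do not meet at infinity, and they have a finite common point $(c_1,c)$. Write $F(c_1,y)=(y-c)(y-c_2)$. Then $(y-c_2)a$ lies in the ideal $(F,t-c_1)$. Hence
\[
\big(v(t-c_1),\ (t-c_1)^{-1}R\,(t-c_2)\big)
\]
is a Pearson pair, with $d_n$ replaced by $d_{n+1}$. After $k+1$ such steps no $d_n$ vanishes.

The operator $\mathcal B=RD$ has the form $\tilde\phi D^2+\psi AD$ with $\deg\tilde\phi\le2$ and $\deg\psi\le1$. It is triangular with diagonal entries $\ka_nd_{n-1}$. These are distinct, because
\[
\ka_nd_{n-1}-\ka_md_{m-1}=\ka_{n-m}d_{n+m-1}.
\]
So $\mathcal B$ has an eigenpolynomial $f_n$ of each degree $n$. Modulo $F$ we have
\[
g(t)(Df)(y)-f(t)(Dg)(y)=(Ag\,Df-Af\,Dg)(y).
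\]
Therefore $g\,\mathcal Bf-f\,\mathcal Bg=R(Ag\,Df-Af\,Dg)$, and $\mathcal B$ is symmetric with respect to $v$. Thus $v(f_nf_m)=0$ for $n\ne m$. If $v(f_n^2)=0$ for some $n$, then $vf_n=0$ and $v$ would be torsion. So $v$ is quasi-definite, and hence classical. Finally, $u\sim vE$ and \eqref{5.2} give \eqref{3.1}.
\end{proof}

\section{Bispectral extensions of the Chebyshev polynomials}\label{se7}

In this section we prove Theorem~\ref{th3.3}. We write $w=\sqrt{\pi^2-4}=z-1/z\in\C((1/x))$, where $z=(\pi+w)/2$ has degree $N$. The symbol $\res$ denotes the coefficient of $x^{-1}$.

\subsection{Necessity}

Let $\cC_0$ be the space of functionals on $\C[t]$ whose Stieltjes series lie in $\C(t)\sqrt{t^2-4}+\C[t]$. These are the functionals $f\mapsto\operatorname{Res}_{z=\infty}f\Omega$, where $\Omega$ is a rational differential in $z$ which is odd under $z\mapsto1/z$. A multi-step operator extends to an operator $\sum b_{\ga,i}(z)\ga\,\delta^i$ on $\C(z)$, with $\delta=z\,d/dz$, which commutes with $z\mapsto1/z$. Integration by parts shows that the entries of $B$ preserve $\cC_0$. They also preserve the torsion functionals, and these two spaces intersect trivially.

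By Lemma~\ref{le5.1}(a), we can write $u=u'+\tau$, where the components of $u'$ lie in $\cC_0$ and those of $\tau$ are torsion. From $uB=\la_0u$ we get $\tau B=\la_0\tau$. As the eigenvalues are distinct, $\tau(p_n)=0$ for $n\ge1$. So $\tau$ is a torsion multiple of $u$, and $\tau=0$. Writing $(\pi(x)-\pi(\xi))/(x-\xi)=\sum_{j<N}g_j(x)\xi^j$, we obtain $S_u=\sum_jg_j(x)S_{u_j}(\pi(x))$. This gives \eqref{3.2}.

\subsection{Construction of the operator}

Conversely, let $u(f)=\res(frw)$ be quasi-definite. Write $r=r_1/r_2$ with polynomials of degrees $m_1,m_2$. Since $u(1)\ne0$, the number $n_0=m_1+N+1-m_2$ is nonnegative. For $n\in\Z$ put $n'=-n-n_0$.

Let $\cC=\C[x]\oplus\C[x]w$, with the conjugation $\bar w=-w$, so that $\bar z=1/z$. Let $V_n$ be the space of elements $\Psi=r_2Q-r_1wp$, with $p,Q\in\C[x]$, such that
\[
\deg\Psi\le m_2-n-1,\qquad\deg\bar\Psi\le m_2-n'-1.
\]
Conjugation exchanges $V_n$ and $V_{n'}$. Since $2r_1wp=\bar\Psi-\Psi$, we have $\deg p\le\max(n,n')$. For $n\ge0$, the two inequalities say exactly that $\deg p\le n$ and $prw-Q=O(x^{-n-1})$. So $V_n$ is one-dimensional, and $p$ is a multiple of $p_n$. For general $n$, the polynomial $p$ is a multiple of $p_{\max(n,n')}$, and it is zero if that index is negative.

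Write $n=Nk+j$ with $0\le j<N$. Then $\Phi=z^k\Psi$ lies in the finite-dimensional space
\[
\cC^{(j)}=\{\Phi\in\cC:\deg\Phi\le m_2-j-1,\ \deg\bar\Phi\le m_1+N+j\},
\]
which does not depend on $k$. Within it, $z^kV_n$ is defined by the condition $z^{-k}\Phi\in r_2\C[x]+r_1w\C[x]$. The element $z$ acts invertibly on the finite-dimensional space $\cC/r_1r_2\cC$. So this condition is a linear system whose coefficients are exponential polynomials in $k$.

For every $k\ge0$ the system has corank one. The vectors of signed minors given by Cramer's rule are therefore solutions for all $k\ge0$, hence for all $k\in\Z$. For each $k\ge0$ at least one of them is nonzero. A generic linear combination is a solution $\Phi_j(k)$ which is an exponential polynomial in $k$ and does not vanish for any $k\ge0$. The corresponding polynomials are
\[
\ph_n=\frac{z^k\,\overline{\Phi_j(k)}-z^{-k}\Phi_j(k)}{2r_1w},\qquad n=Nk+j\in\Z.
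\]

In the spirit of the bispectral Darboux factorizations of \cite{BHY}, we define for $\ga\in\C^*$
\[
Bf=\sum_{n\in\Z}\ga^n\,u(\ph_nf)\,\ph_n.
\]
The sum is finite, and $Bp_m=\la_mp_m$, where $\la_m=\sum_{n\in\{m,m'\}}\ga^nu(\ph_n^2)$. This is a Laurent polynomial in $\ga$ whose highest power is exactly $\ga^m$. So the eigenvalues are pairwise distinct for all but countably many $\ga$.

It remains to show that $B$ has finite order. Fix $\xi\in\C$ with $r_1(\xi)(\pi(\xi)^2-4)\ne0$. The $\cC^{(j)}$-valued sequences $\Theta_j(k)=\ga^n\ph_n(\xi)\Phi_j(k)$ are exponential polynomials in $k$. They satisfy a common recurrence $\sum_i\varphi_i\Theta_j(k+i)=0$, where $\varphi(z)=\sum_i\varphi_iz^i$ is nonzero and has degree bounded independently of $\xi$. Since $u(\ph_nr_2f)=-\res(fz^{-k}\Phi_j(k))$, we have
\begin{equation}\label{7.1}
\big(B(r_2f)\big)(\xi)=-\sum_{j<N}\sum_{k\in\Z}\res\big(fz^{-k}\Theta_j(k)\big).
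\end{equation}
For any fixed $\Phi\in\cC$ we have $\res(z^{-k}\Phi)=-\res(z^k\bar\Phi)$, which vanishes for large $|k|$. So the right side of \eqref{7.1} is a finite sum for every $f\in\cC$. Shifting $k$ shows that it vanishes when $f\in\varphi(z)\cC$. Hence $f\mapsto(Bf)(\xi)$ vanishes on all multiples of $r_2\,\varphi(z)\varphi(1/z)$, which is a nonzero polynomial in $x$ of bounded degree. This completes the proof of Theorem~\ref{th3.3}.\qed

\begin{Example}\label{ex7.1}
Let $x_1=2+\frac12$ and $x_2=3+\frac13$, and consider the positive weight
\[
\frac{(x-x_1)(x-x_2)}{\sqrt{4-x^2}},\qquad-2<x<2.
\]
By Theorem~\ref{th3.3}, its orthogonal polynomials are eigenfunctions of an operator of finite order with distinct eigenvalues. No such operator has all its entries on one lattice, for any choice of $\pi$.

Indeed, the multipliers would then generate a group of rank at most one. Let $\alpha_n$ be the coefficient of $x^{n-1}$ in $p_n$. The number $(\la_n-\la_{n-1})\alpha_n$ is the coefficient of $x^{n-1}$ in $Bx^n$. By \eqref{4.2}, on some arithmetic progression $\alpha_n$ would be a rational function of $n$ and of a single exponential. On the other hand, put $T_n(z+1/z)=z^n+z^{-n}$. For $n\geq1$, Christoffel's formula gives
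\[
x_1+x_2-\alpha_n=\frac{T_{n+2}(x_1)T_n(x_2)-T_{n+2}(x_2)T_n(x_1)}{T_{n+1}(x_1)T_n(x_2)-T_{n+1}(x_2)T_n(x_1)}=\rho(2^n,3^n).
\]
As its arguments tend to $0$ or $\infty$, the rational function $\rho$ has the four different limits $2^{\pm1}+3^{\pm1}$. So it is not a function of a single monomial, which is a contradiction.

A similar phenomenon is known for the wave functions of KP solitons, which satisfy spectral equations with arbitrary translations \cite{Ka}.
\end{Example}

We end with some remarks on the scope of the results.

\begin{Remark}
Let $x_s$ be infinitely many distinct points. Suppose that $\sum_{s'}A_{s,s'}p_n(x_{s'})=\la_np_n(x_s)$, with a bounded number of nonzero entries in each row of $A$ and with infinitely many eigenvalues. Then Theorem~\ref{th3.1} applies. Moreover, $A_{s,s'}\ne0$ implies $P_B(x_s,x_{s'})=0$. So $\pi(x_s)$ and $\pi(x_{s'})$ differ by one of finitely many lattice steps. This extends the determination of the grid in \cite{VZ1} to equations of any length, and it requires no ordering of the points.
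\end{Remark}

\begin{Remark}
The set $\cS$ contains all roots of $\pi(y)=\pi(x)$. Hence every $N$-th root of unity is a product of multipliers of branches of $B$. If these multipliers generate a torsion-free group, then $\pi$ is affine, and \eqref{3.1} says that $u$ itself is equivalent to a classical functional. This covers differential operators and the $q$-difference operators of \cite{HI,I}. In general, Theorem~\ref{th3.1} shows that reflections and rotations can enter only through the fibers of one polynomial. This gives the general form of the operators asked for in \cite{VZ2}.
\end{Remark}

\begin{Remark}
Polynomials $\pi$ of every degree are needed. Let $v$ be classical with second-order operator $\mathcal B$, and let $\rho$ be a polynomial of degree $N-1$. Suppose that $u=vE\rho$ is quasi-definite, as it is for the polynomial mappings of Geronimo and Van Assche \cite{GV}. The operator $Bf=\big(\mathcal BE(\rho f)\big)(\pi(x))$ has finite order, is symmetric, and does not raise degrees. It is therefore diagonal in the basis $p_n$, and it has infinitely many eigenvalues.
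\end{Remark}

\begin{Remark}
In case (i) of Theorem~\ref{th3.1}, formula \eqref{3.1} is necessary but not sufficient. For example, Krall polynomials carry masses only at special points \cite{CS}. The constructions of \cite{DI,HI,I} provide large families of admissible $r$ and $s$.
\end{Remark}

\end{document}
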